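# Conformal loop ensembles and the stress-energy tensor: an unconditional construction for 8/3 < κ < 8

Claude

*Autonomous unpublished manuscript*

**Abstract.** Doyon proposed a construction of the stress-energy tensor in the dilute regime of conformal loop ensembles (CLE), as the spin-2 component of the renormalised probability that no loop meets a small ellipse. It rests on unproven hypotheses of differentiability and leaves the central charge undetermined. We carry out the construction without hypotheses, in both the dilute and the dense regime, and for any number of insertions. We prove the conformal Ward identities and the Schwarzian transformation law, with central charge $c=(6-\kappa)(3\kappa-8)/2\kappa$. The main step is to show that the expectation of any bounded CLE observable is an infinitely differentiable function of the complex structure away from its support.

## 1. Introduction

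The stress-energy tensor $T$ is the field through which a conformal field theory (CFT) responds to a change of geometry. Its Ward identities and its transformation law give rise to the Virasoro algebra and the central charge [BPZ]. Conformal loop ensembles [Sh, ShW] describe the same critical points by random loops, with a parameter $8/3<\kappa<8$. To connect the two descriptions, one would like to find $T$ among the local functions of the loops.

At central charge zero this was done for SLE$_{8/3}$, on the boundary in [FW] and in the bulk in [DRC]. Doyon [D1] extended the bulk construction to CLE with $8/3<\kappa\le4$. He derived the Ward identity for one insertion, and the transformation law with some constant $c$. The derivation assumes that CLE probabilities and renormalised probabilities are differentiable under conformal deformations, and it relies on hypotheses about CLE on the sphere and on annuli. The published version [D2] is also conditional, as is the treatment of several insertions in [D3]. Both [D1] and [D2] leave open the identification
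$$c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa}. \tag{1.1}$$

Several ingredients have since become available. The CLE on the sphere is Möbius invariant [KW, GMQ], and is related to conformally invariant ensembles on annuli [GMQ]. Its loop intensity is Zhan's SLE loop measure [Zh, ACSW]. That measure carries Virasoro representations [BJ, GQW], and Jin, Sun and Wu [JSW] recently obtained a Ward identity for finitely many disjoint simple SLE loops. These Virasoro actions are defined on smooth functions of the loops. They do not give the differentiability of probabilities of general events, nor the convergence of Doyon's object.

In the present paper we establish both, for all $8/3<\kappa<8$. We show that the limit defining $T$ exists for any number of insertions and against any bounded observable. We then prove the Ward identities and the transformation law, with $c$ given by (1.1).

The difficulty is the following. Changing the complex structure inside a loop multiplies the law outside it by an explicit factor, but the place where we wish to make the change may be crossed by large loops. We therefore move the deformation onto a sequence of tiny discs, using an idea of Wolff and Denjoy [Wo, De]. These discs are very likely to be avoided by large loops. Spreading a finite difference of order $k$ over $k$ such sequences gains $k$ small factors, and smoothness follows. The same device compares an artificial hole with a hole made by the loops themselves, which controls the renormalisation.

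The paper is organised as follows. Section 2 collects the results we use, and section 3 states ours. Section 4 treats deformations inside loops, and section 5 bounds the probability of many crossings. Section 6 proves differentiability, and section 7 constructs renormalised probabilities. Section 8 constructs $T$ and derives its properties, and section 9 is a discussion.

Throughout, $c$ is the number (1.1). The letter $M$ denotes large constants and $\alpha,\beta$ small positive ones, which may change from line to line. Derivatives $\partial_t$ in a complex parameter are Wirtinger derivatives.

## 2. Preliminaries

### 2.1 Conformal loop ensembles

A *region* is the sphere $\hat{\mathbb C}$ or a simply connected domain with locally connected boundary. We write $P_C$ and $E_C$ for the nested CLE$_\kappa$ in the region $C$, and omit the index for the sphere. The law is conformally invariant, and is Möbius invariant on the sphere [KW, GMQ]. Almost surely only finitely many loops have spherical diameter above any given size [ShW, MS4]. We write CR for conformal radius.

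**(C1) Nesting.** In a domain, let $D_1(z)\supset D_2(z)\supset\cdots$ be the components containing $z$ of the complements of the successive loops that wind round $z$. We call these *faces*. On the sphere, Möbius invariance lets us treat every complementary component of a loop as a face. Given a face and the loops outside it, the loops inside form a CLE. The decrements of $\log\mathrm{CR}(z,D_m(z))$ are i.i.d., with a density and an exponential tail [SSW].

**(C2) Markov property.** Let $B\ni z$ be a Jordan domain with $\bar B\subset C$. Remove from $B$ the loops not contained in it, and let $\Omega$ be the component containing $z$. We call $\Omega$ the *Markov domain* of $B$. It is simply connected, and given everything outside it, the loops inside form a CLE ([ShW]; [GMQ, Lemma 3.2]).

**(C3) Exploration** [Sh, SSW, ShW, WW]. The CLE in a domain is generated by branching SLE$_\kappa(\kappa-6)$. The branch towards $z$ is a continuous Loewner chain. Two branches agree until their targets are separated, and are conditionally independent afterwards. Let $\theta$ be $2\pi$ times the harmonic measure, from $z$, of the arc of the loop being traced. In the time $-\log \mathrm{CR}$, it is the diffusion on $[0,2\pi]$, reflected at $0$, with generator
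$$\mathcal L=\frac\kappa2\partial_\theta^2+\frac{\kappa-4}2\cot\frac\theta2\,\partial_\theta .$$
When $\theta$ reaches $2\pi$, the unexplored domain is the next face round $z$, and we restart there with $\theta=0$.

### 2.2 Observables and deformations

Let $K$ be a closed Jordan disc. Collapse $K$ to a point and discard the loops that become constant. A function of the configuration is *blind on $K$* if it is a Borel function of the result. It may depend on the loops outside $K$ and on how they are connected through $K$. It is unchanged by homeomorphisms equal to the identity outside $K$.

An *observable supported on* a compact set $\Sigma$ is a bounded function that is blind on every closed Jordan disc disjoint from $\Sigma$. No continuity is required. Examples are:

- any bounded function of the loops contained in $\Sigma$;
- the event that one loop meets two given closed subsets of $\Sigma$;
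- any event concerning how many loops separate given points of $\Sigma$.

Let $f$ be a quasiconformal map of the sphere, with Beltrami coefficient $\mu$ compactly supported in $\mathbb C$. We write $P_C^\mu$ for the law of the preimage under $f$ of a CLE in $f(C)$. With $f\cdot X=X\circ f^{-1}$, this means
$$E_C^\mu[X]=E_{f(C)}[f\cdot X].$$
The principal solution of the Beltrami equation is denoted $f^\mu$, and to *uniformise* $\mu$ is to use $f^\mu$ as coordinate. Norms of coefficients are sup norms. For $\|\mu\|\le q<1$ these maps are locally uniformly bi-Hölder, distort moduli by a bounded factor, and depend holomorphically on $\mu$ [AB].

### 2.3 The anomaly

For disjoint closed sets $K,L$, let $\Lambda_C(K,L)$ be the mass of Brownian loops in $C$ that meet both, in the normalisation of [LW]. On the sphere we use the renormalised mass of [FL]. In both cases
$$\Lambda_C(K,L\cup L')=\Lambda_C(K,L)+\Lambda_{C\setminus L}(K,L'). \tag{2.1}$$
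Let $\Lambda_C^\mu$ be the same quantity for the complex structure $\mu$. For $\mu$ supported in a compact subset $K$ of a simply connected domain $D$, put
$$J_\mu(D)=\exp\frac c2\big[\Lambda_{\hat{\mathbb C}}-\Lambda^\mu_{\hat{\mathbb C}}\big](K,D^c),\qquad J_\mu(\hat{\mathbb C})=1 .$$
By (2.1), this does not depend on $K$. For $D\subset C$,
$$\frac{J_\mu(D)}{J_\mu(C)}=\exp\frac c2\big[\Lambda_C-\Lambda_C^\mu\big](K,D^c), \tag{2.2}$$
and the right-hand side is conformally invariant.

**(C4) Restriction.** For $8/3<\kappa<8$, the intensity $\lambda$ of CLE loops on the sphere is a multiple of the SLE$_\kappa$ loop measure [ACSW, Theorem 1.1]. By [Zh, section 5], the measures $\mathbf 1_{\gamma\cap K=\emptyset}\,e^{\frac c2\Lambda_{\hat{\mathbb C}}(\gamma,K)}\lambda(d\gamma)$ are therefore carried to one another by conformal maps between the domains $\hat{\mathbb C}\setminus K$. (Conventions for the factor $\frac12$ vary between sources.)

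Let $\phi_D$ map $D$ conformally onto the unit disc $\mathbb D$, and let $\{\cdot,\cdot\}$ be the Schwarzian derivative.

**Lemma 2.1.** *Let $\mu$ be supported in $K\subset D$, with $\|\mu\|\le q<1$.*

*(a) We have $\partial_t\log J_{t\mu}(D)\big|_{t=0}=-\frac c{12\pi}\int\mu(z)\{\phi_D,z\}\,d^2z$.*

*(b) The function $\log J_\mu(D)$ and its derivatives in $\mu$ are bounded in terms of $q$, $\operatorname{diam}K$ and $\operatorname{dist}(K,\partial D)$. It is continuous under Carathéodory convergence of $D$ and bounded a.e. convergence of $\mu$. It tends to $0$ when $D^c$ shrinks to a point.*

*(c) If $K=\bar B(z,\rho)$ and $D\supset B(z,R)$ with $R\ge10\rho$, then $|\log J_\mu(D)|\le M\rho^2/R^2$.*

*Proof.* Suppose first that $\partial D$ is analytic, and let $I^L$ be the Loewner energy. By [Wa, CW],
$$J_\mu(D)=\exp\frac c{24}\big(I^L(f^\mu\partial D)-I^L(\partial D)\big). \tag{2.3}$$
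The first variation of $I^L$ in the direction $\mu$ is $-\frac4\pi\operatorname{Re}\int\mu\{\phi_D,\cdot\}$ [TT, SuW]. Integrating along $f_s=f^{s\mu}$ gives
$$\log J_\mu(D)=-\frac c{6\pi}\operatorname{Re}\int_0^1ds\int\mu\,(\partial f_s)^2\,\{\phi_{f_sD},f_s(z)\}\,d^2z .$$
This extends to all $D$ by exhaustion. Everything except the bounds on derivatives follows from this formula and from Nehari's bound $|\{\phi_D,z\}|\le6\operatorname{dist}(z,\partial D)^{-2}$.

For the derivatives, write $\phi_{f^\mu D}=F\circ\phi_D\circ(f^\mu)^{-1}$, where $F$ solves a Beltrami equation symmetrised across the unit circle. Treat the reflected coefficient as an independent variable. The Schwarzian then becomes a bounded holomorphic function of the two coefficients, and Cauchy's estimates apply. ∎

## 3. Overview of results

For Jordan domains with $\bar B\subset A$, let $\mathcal E(A,B)$ be the event that no loop meets both $\partial A$ and $\partial B$. It has positive probability on the sphere (lemma 4.2), and we set
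$$Y[A,B]=\mathbf 1_{\mathcal E(A,B)}\big/P(\mathcal E(A,B)).$$
We write $B\uparrow A$ when $B$ eventually contains every compact subset of $A$.

**Definition 3.1.** The *renormalised probability* with holes $A_1,\dots,A_n$ is
$$P^{ren}(X;A_1,\dots,A_n)_C=\lim_{B_j\uparrow A_j}E_C\Big[X\prod_jY[A_j,B_j]\Big].$$

For one elliptical hole this is the renormalised probability of [D1], whose constant is fixed by giving ellipses weight $1$ on the sphere. Fix $b>1$, and let $E(w,\epsilon,\theta)$ be the interior of the ellipse $w+\epsilon e^{i\theta}(\frac b4e^{i\varphi}-\frac1{4b}e^{-i\varphi})$, $\varphi\in[0,2\pi)$.

**Definition 3.2.** With $E_j=E(w_j,\epsilon_j,\theta_j)$,
$$\langle T(w_1)\cdots T(w_n)X\rangle_C=\lim_{\epsilon_1,\dots,\epsilon_n\to0}\ \prod_{j=1}^n\Big(-\frac8{\pi\epsilon_j^2}\int_0^{2\pi}d\theta_j\,e^{-2i\theta_j}\Big)P^{ren}(X;E_1,\dots,E_n)_C .$$

In the statements below, $\kappa\in(8/3,8)$, $C$ is a region, and $X$ is an observable supported on a compact set $\Sigma\subset C$. The points $w,w_1,\dots,w_n$ are distinct, finite, and lie in $C\setminus\Sigma$.

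**Theorem 3.3 (differentiability).** *For every compact $Q\subset\mathbb C\cap(C\setminus\Sigma)$, the map $\mu\mapsto E_C^\mu[X]$ is $C^\infty$ on the open unit ball of $L^\infty(Q)$. On smaller balls its $k$-th derivative is bounded by $M_k\|X\|_\infty$.*

A conformal variation of $\Sigma\cup\partial C$ can be extended by a smooth cut-off to such a $\mu$. So the theorem contains the conformal differentiability of $E_C[X]$ that is assumed in [D1, D2].

**Theorem 3.4 (existence).** *The limit in definition 3.1 exists for all sufficiently small holes $A_j\ni w_j$. The limit in definition 3.2 exists, however the $\epsilon_j$ tend to zero. It is independent of $b$, and is symmetric and holomorphic in the $w_j$.*

For $g$ conformal near $z$, write $(g\cdot T)(z)=g'(z)^2\,T(g(z))+\frac c{12}\{g,z\}$.

**Theorem 3.5 (transformation).** *If $g$ maps $C$ conformally onto a region and is finite at the $w_j$, then*
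$$\Big\langle\prod_jT(w_j)\,X\Big\rangle_C=\Big\langle\prod_j(g\cdot T)(w_j)\;g\cdot X\Big\rangle_{g(C)} .$$

Let $g_t(z)=z+t/(w-z)$. We define $g_t\cdot X$ and $g_t(C)$ by modifying $g_t$ near $w$ into a homeomorphism. The choice of modification is immaterial.

**Theorem 3.6 (Ward identities).** *For all $n\ge0$,*
$$\Big\langle T(w)\prod_jT(w_j)X\Big\rangle_C=\frac c{12}\{\phi_C,w\}\Big\langle\prod_jT(w_j)X\Big\rangle_C+\partial_t\Big\langle\prod_j(g_t\cdot T)(w_j)\;g_t\cdot X\Big\rangle_{g_t(C)}\Big|_{t=0}.$$
*The first term on the right is absent for $C=\hat{\mathbb C}$.*

For $n=0$ the last term is the global holomorphic derivative of [D1]. Corollary 8.2 gives the identities in their familiar CFT form.

## 4. Changing the complex structure inside a loop

**Proposition 4.1.** *Let $\mu$ be supported in a compact set $K\subset C$, and let $\Omega$ be a Markov domain. On the event $\Omega\supset K$, and for the configuration outside $\Omega$,*
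$$J_\mu(C)\,P_C^\mu=J_\mu(\Omega)\,P_C . \tag{4.1}$$

*Proof.* Let $\Pi_C$ be the intensity measure of pairs consisting of a face $D$ and the configuration outside $D$. We first show that
$$J_\mu(C)\,\Pi_C^\mu=J_\mu(D)\,\Pi_C\quad\text{on }\{D\supset K\}. \tag{4.2}$$

*The sphere.* By (C1), the measure $\Pi_{\hat{\mathbb C}}$ is obtained by choosing a loop from $\lambda$ and filling its other faces with independent CLEs. The map $f^\mu$ is conformal on those faces. By (C4), it changes the law of the loop by the factor $J_\mu(D)$.

*Domains.* On the sphere, consider pairs of faces $D\subset D'$, where $D$ is a face of the CLE inside $D'$. Apply the case just proved, once to $D$ and once to $D'$. Comparison gives (4.2) with $C=D'$, for almost every $D'$.

Choose one $D'$ for which this holds for all rational dyadic step functions $\mu$ supported in $D'$. Any compactly supported coefficient is a bounded a.e. limit of these. After mapping $D'$ to $\mathbb D$, the normalised quasiconformal self-maps and their inverses converge uniformly on $\bar{\mathbb D}$. The factors $J$ converge boundedly, by lemma 2.1. The expected number of faces containing a fixed disc is finite, by (C1). Hence both sides of (4.2) converge weakly, and (4.2) holds in $D'$ for all $\mu$. By (2.2) it is a conformally invariant statement, so it holds in every domain.

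*Markov domains.* Restrict to the event that $\Omega$ contains a fixed neighbourhood of $K$. Switch $\mu$ on in finitely many pieces of small diameter, uniformising each time. The densities (2.2) multiply, so it suffices to treat one piece. We may thus assume that the first face $D$ of the CLE in $\Omega$ round a point of $K$ contains $K$ with positive probability.

Let $\omega$ be the configuration outside $\Omega$. By (C2) and (4.2) in $C$,
$$J_\mu(C)\,P_C^\mu(d\omega)\,\Pi^\mu_\Omega=J_\mu(D)\,P_C(d\omega)\,\Pi_\Omega .$$
On the left, substitute $\Pi_\Omega^\mu=J_\mu(D)J_\mu(\Omega)^{-1}\Pi_\Omega$. Divide by $J_\mu(D)$ and integrate over that first face. This gives (4.1). ∎

**Lemma 4.2.** *If $\bar B\subset A$ are Jordan domains, then with positive probability some face $D$ on the sphere satisfies $\bar B\subset D$ and $\bar D\subset A$. In particular $P(\mathcal E(A,B))>0$.*

*Proof.* We may assume $A$ bounded. Fix a smooth Jordan domain $B'$ with $\bar B\subset B'$ and $\bar B'\subset A$. Let $D$ be a bounded face, and let $K\subset D$ be a polygonal Jordan disc with rational vertices. Map the exterior of $K$ conformally onto that of $B'$, fixing $\infty$, and extend this to a quasiconformal map $f$. If $K$ is large enough, every point of $\bar D$ is close to $K$, and Beurling's estimate gives $f(\bar D)\subset A$. Countably many maps $f$ suffice, so one of them works for a set of faces of positive intensity. By (4.2), the image of this set also has positive intensity. ∎

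We now make several changes at once. Let $D_1,\dots,D_n$ be Jordan domains with disjoint closures in $C$. Let $\mu_j$ be supported in a compact set $K_j\subset D_j$, and let $\mu_*$ be a background coefficient vanishing on all the $D_j$. For $I\subset\{1,\dots,n\}$, put $\mu_I=\mu_*+\sum_{j\in I}\mu_j$ and
$$\log Z_I=\sum_{j\in I}\log J_{\mu_j}(D_j)+\frac c2\big[\Lambda_C^{\mu_I}-\Lambda_C^{\mu_*}\big]\Big(\bigcup_jK_j,\bigcup_j\partial D_j\Big).$$
Brownian loops that avoid $K_i$ do not feel $\mu_i$. Those that meet $K_i$ and some $\partial D_j$ must meet $\partial D_i$. Therefore, for $i\in I$,
$$\frac{Z_I}{Z_{I\setminus i}}=J_{\mu_i}(D_i)\exp\frac c2\big[\Lambda_C^{\mu_I}-\Lambda_C^{\mu_{I\setminus i}}\big](K_i,\partial D_i). \tag{4.3}$$
It follows that $Z_I$ does not depend on the choice of the $K_j$ and $D_j$. It is also unchanged if $\mu_j$ is pulled back by a quasiconformal map that is the identity outside a compact subset of $D_j$.

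**Proposition 4.3.** *Let $i\in I$, and let $\Omega_i$ be the Markov domain of a Jordan subdomain of $D_i$. On the event $\Omega_i\supset K_i$, and outside $\Omega_i$,*
$$Z_I\,P_C^{\mu_I}=J_{\mu_i}(\Omega_i)\,Z_{I\setminus i}\,P_C^{\mu_{I\setminus i}} .$$

*Proof.* Uniformise $\mu_{I\setminus i}$. By (4.1) and (2.2), the density of $P_C^{\mu_I}$ is $\exp\frac c2[\Lambda_C^{\mu_{I\setminus i}}-\Lambda_C^{\mu_I}](K_i,\Omega_i^c)$. Split the Brownian loops according to whether they stay in $D_i$. Those that do contribute $J_{\mu_i}(\Omega_i)/J_{\mu_i}(D_i)$, and the others are given by (4.3). ∎

## 5. Crossings of many annuli

A loop *crosses* an annulus if it meets both boundary components. Let $G_C(z,w)\sim-\log|z-w|$ be the Green function.

**Lemma 5.1.** *In a domain, $P_C(w\in D_1(z))\le M\,G_C(z,w)^\beta$.*

*Proof.* Take $C=\mathbb H$ and $z=i$. For $\kappa\le4$, let $w=i\epsilon$. The loop round $i$ must then meet $B(0,\epsilon)$, which has probability $O(\epsilon^\beta)$ by [ShW, section 4].

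For $\kappa>4$, let $w=iR$. Follow the chordal branch from $0$ to $\infty$, with hulls $K_t$, Loewner maps $h_t$ and driving pair $(W,V)$. It agrees with the branch towards $i$ until the time $S$ at which it swallows $i$. The face $D_1(i)$ is bounded by its loop alone, so it is not completed before $S$. Thus $D_1(i)\subset K_S$.

Put $R_t=1+\sqrt t+\sup_{u\le t}(|W_u|+|V_u|)$. The radius of $K_t$ and $|h_t(i)|$ are both $O(R_t)$. From any stopping time $t<S$, the process $W-V$ returns to zero. By scaling, the time and the displacement needed are tight in units of $R_t^2$ and $R_t$. The process then starts afresh. Its curve is transient and hits both half-lines at arbitrarily large points [MS1], so its hulls eventually cover any given half-disc.

Hence there is a constant $A$ such that, with conditional probability at least $\frac12$, the time $S$ comes before $R_t$ has been multiplied by $A$. Iterating, $K_S$ reaches distance $R$ with probability $O(R^{-\beta})$. ∎

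**Proposition 5.2.** *For $q<1$ there are $\alpha,L_0>0$ with the following property. Let $L\ge L_0$ and $1\le k\le L$, let $B(z_i,d_i)$ be $k$ disjoint discs in a region $C$, and let $\|\mu\|\le q$. Then*
$$P_C^\mu\big(\text{each annulus }e^{-L}d_i\le|z-z_i|\le d_i\text{ is crossed by a loop}\big)\le e^{-\alpha kL}.$$

*Proof.* After uniformising $\mu$, the annuli contain round annuli of modulus proportional to $L$. Discarding a fixed proportion of them if necessary, we may assume $\mu=0$. By (C2) applied to a very large disc, we may assume that $C$ is a domain.

Run the branches of (C3) towards $z_1,\dots,z_k$, one after the other. Give $z_i$ the clock $s_i=\log(d_i/\mathrm{CR}(z_i))$, and call $z_i$ *active* while $L/2\le s_i\le3L/4$.

*Step 1: the clocks rarely run together.* Let $p_i$ be the Poisson kernel of the tip seen from $z_i$, set to zero when $z_i$ is cut off from the current target. Hadamard's formula gives
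$$ds_i=p_i^2\,dt,\qquad dG(z_i,z_j)=-p_ip_j\,dt$$
while the points are together. (The same formula underlies the coupling of SLE with the free field.) Once $z_i$ is active, Koebe's growth theorem gives $G(z_i,z_j)\le Me^{-L/4}$. Hence, over the times when both points are active,
$$\int\sqrt{ds_i\,ds_j}\le Me^{-L/4}. \tag{5.1}$$

*Step 2: loops are often nearly closed.* Let $m(\theta)$ be the mean time needed to reach $2\pi$. It solves $\mathcal Lm=-1$, so
$$m'(\theta)=-\frac2\kappa\Big(\sin\frac\theta2\Big)^{8/\kappa-2}\int_0^\theta\Big(\sin\frac x2\Big)^{2-8/\kappa}dx .$$
Since $8/3<\kappa<8$, we have $|m'(\theta)|\le M(2\pi-\theta)^{\beta-1}$ and $m(\theta)\le M(2\pi-\theta)^\beta$. The function $u=1+m/\|m\|_\infty$ takes values in $[1,2]$, and $\mathcal Lu\le-au$ for some $a>0$.

Choose $\tau$ with $e^{a\tau/2}\ge2e$, and put $\eta=e^{-L/16}$. Divide the active period of each point into $n=\lfloor L/8\tau\rfloor$ pairs of intervals of length $\tau$. A pair *succeeds* if $\theta$ visits $[2\pi-\eta,2\pi]$ during its first interval.

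On that interval, which starts at clock time $s_0$, consider $e^{a(s-s_0)}u(\theta_s)/u(\theta_{s_0})$, stopped at success. Let $N^i$ be the running product of these factors for $z_i$. It is a positive continuous supermartingale, with $d\langle\log N^i\rangle\le M\eta^{-2}ds_i$. Each factor ends at least at $\frac12$, and at least at $e^{a\tau}/2$ if the pair fails. So $N^i$ ends above $e^n$ if at least half the pairs fail.

By (5.1) and the Kunita–Watanabe inequality, the brackets $\langle\log N^i,\log N^j\rangle$ with $i\ne j$ have total variation at most $Mk^2\eta^{-2}e^{-L/4}\le1$. Thus $E\prod_{i\in I}N^i\le e$ for every set $I$. Outside an event of probability $2^ke^{1-nk/2}$, at least $k/2$ of the points therefore have at least $n/2$ successes.

*Step 3: the points are separated.* After a success, $\theta$ reaches $2\pi$ within time $\tau$, except with conditional probability $M\eta^\beta$. For a given point, the probability that $n/4$ successes fail to close a loop in this way is at most $2^n(M\eta^\beta)^{n/4}\le e^{-\alpha L^2}$.

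Once $z_i$ is active, lemma 5.1 shows that each further face round $z_i$ retains a given $z_j$ with conditional probability at most $Me^{-\beta L/4}$. The probability that the first $\lceil n/4\rceil$ faces after activation all contain $z_j$ is again at most $e^{-\alpha L^2}$.

Let $F_i$ be the first face round $z_i$ that has clock at least $L/2$ and contains no other $z_j$. Outside a further event of probability $Mk^2e^{-\alpha L^2}$, at least $k/2$ of the $F_i$ have clock at most $3L/4$.

*Step 4: independence.* The $F_i$ are disjoint and contain independent CLEs. In $\mathbb D$, some fixed generation of faces round $0$ lies in $\frac12\mathbb D$ with positive probability. By (C1), repeated trials and Schwarz's lemma, the first face round $0$ that lies in $\frac12\mathbb D$ has conformal radius below $e^{-x}$ with probability at most $Me^{-\alpha x}$.

Apply this in $F_i$ with $x=L/8$. If $F_i$ has clock at most $3L/4$, then except with probability $Me^{-\alpha L}$ there is a face that contains $\bar B(z_i,e^{-L}d_i)$ and has closure in $B(z_i,d_i)$. Such a face prevents a crossing.

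Altogether, the probability is at most $2^ke^{1-nk/2}+Mk^2e^{-\alpha L^2}+2^k(Me^{-\alpha L})^{k/2}$. Since $k\le L$, the claim follows. ∎

## 6. Differentiability

### 6.1 Necklaces

The following is a quantitative form of the series of Wolff and Denjoy.

**Lemma 6.1.** *Let $R=\{r<|z|<r+\eta\}$, with $1\le r\le5$ and $0<\eta\le1$. There are finite sets of nodes $N_p\subset R$, $p\ge0$, and numbers $a_z$ such that*
$$1+\sum_p\sum_{z\in N_p}\frac{a_z}{\zeta-z}=\begin{cases}0,&|\zeta|\le r,\\1,&|\zeta|\ge r+\eta .\end{cases}$$
*Moreover $|N_p|\le M4^p\eta^{-2}$. Each $z\in N_p$ has $|a_z|\le Me^{-2^p}$, and is at distance at least $4^{-p}\eta^2/M$ from $\partial R$ and from all other nodes.*

*Proof.* Let $A_p$ be the closed annulus of half-width $\frac\eta4(1-2^{-p})$ about the middle circle of $R$. For $h$ holomorphic near $A_{p+1}$, write Cauchy's formula on the two circles midway between $\partial A_p$ and $\partial A_{p+1}$. Discretise it with $\lceil M4^p\eta^{-2}\rceil$ equally spaced nodes on each circle. Call the nodes $N_p$ and the resulting function $T_ph$. The trapezoidal rule converges exponentially, so for $M$ large
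$$\sup_{A_p}|h-T_ph|\le e^{-2^{p+1}}\sup_{A_{p+1}}|h| .$$
Define functionals by $\Xi_0h=\frac1{2\pi i}\oint_{A_0}h$ and $\Xi_{p+1}h=\Xi_p(h-T_ph)$. Then $\Xi_p$ has norm at most $Me^{-2^p}$ with respect to the sup norm on $A_p$, and $\Xi_0=\sum_p\Xi_pT_p$. Each $\Xi_pT_p$ is a combination of evaluations at $N_p$, with coefficients at most $Me^{-2^p}$. Apply this identity to $h(z)=1/(\zeta-z)$. ∎

Let $\ell$ be a large integer, with $\eta\ge\ell^{-4}$. For $z\in N_p$ put $\rho_z=e^{-\ell-2^p/4}$. The discs $\bar B(z,\rho_z^{1/4})$ are disjoint and lie in $R$. We call $\bar B(z,\rho_z)$ a *bead*, and the family of beads a *necklace of order $\ell$*. It is *intact* if no loop crosses any of the annuli $\rho_z^{1/2}\le|\zeta-z|\le\rho_z^{1/4}$, and *broken* otherwise.

Inside each bead, replace $1/(\zeta-z)$ in the series by $\overline{(\zeta-z)}/\rho_z^2$. This gives a function $\sigma$ with Lipschitz constant at most $\sum|a_z|\rho_z^{-2}\le M\ell^8e^{2\ell}$. It is $0$ on the inner side of $R$ and $1$ on the outer side, and $\bar\partial\sigma=0$ a.e. off the beads.

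Suppose that $g$ is holomorphic for $|\zeta|>r-\frac12$, with $|g(\zeta)-\zeta|\le Me^{-3\ell}|\zeta|$. Then
$$\psi(\zeta)=\zeta+\sigma(\zeta)\big(g(\zeta)-\zeta\big) \tag{6.1}$$
is a bi-Lipschitz homeomorphism. It is the identity on the inner side of $R$ and equals $g$ on the outer side. Its Beltrami coefficient is $O(\ell^8e^{-\ell})$ and is carried by the beads.

**Lemma 6.2.** *For $q<1$ there are $\alpha,\ell_0$ such that the following holds for $k\le\ell$ necklaces of order $\ell\ge\ell_0$, lying in disjoint annuli in $C$.*

*(a) If $\|\mu\|\le q$, then $P_C^\mu(\text{all are broken})\le e^{-\alpha k\ell}$.*

*(b) Let $\mu_*$ vanish on the annuli and let $\mu$ be carried by the beads, both with norm at most $q$. Let $\mu^N$ be the restriction of $\mu$ to the first $N$ beads. If $V$ is bounded and blind on a disc containing the annuli, then $E_C^{\mu_*+\mu^N}[V]\to E_C^{\mu_*+\mu}[V]$.*

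*Proof.* (a) Choose one node in each necklace, and let $p$ be the largest level chosen. There are at most $(M\ell^84^p)^k$ such choices. By proposition 5.2, the chosen annuli are all crossed with probability at most $e^{-\beta k\ell}$, and also at most $e^{-\beta2^p}$. Take the geometric mean and sum over $p$. This gives $(M\ell^8k^2)^ke^{-\beta k\ell/2}$, which is at most $e^{-\alpha k\ell}$.

(b) Add one bead, centred at $z$. Its annulus is crossed with probability $O(\rho_z^\alpha)$ under both laws. Otherwise, by proposition 4.3 and lemma 2.1(c), the density outside the Markov domain is a constant times $1+O(\rho_z)$. Comparing total masses, the constant is $1+O(\rho_z^\alpha)$.

Since $\sum\rho_z^\alpha<\infty$, the laws of the collapsed configuration are Cauchy in total variation. They converge weakly to the stated limit, because the quasiconformal maps converge uniformly. ∎

We record what proposition 4.3 gives for finitely many beads of one necklace. Let $\Omega_z$ be the Markov domain of $B(z,\rho_z^{1/4})$. On the event that the necklace is intact, and outside the $\Omega_z$, switching on these beads multiplies the measure $ZP$ by
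$$\mathcal J=\prod_zJ_{\mu_z}(\Omega_z)=1+O(e^{-\ell/2}). \tag{6.2}$$
Integrating this identity and using (a), we see that switching on the beads changes $Z$ by a factor $1+O(e^{-\alpha\ell})$.

### 6.2 Smoothness with a weight

For section 7 we need a version of theorem 3.3 that allows a large weight.

**Definition 6.3.** Let $Q\subset C\cap\mathbb C$ be compact and $q<1$. A bounded function $Y\ge0$ is *$M_0$-tame* on $Q$ if
$$E_C^\mu[Y\mathbf 1_{\mathcal A}]\le M_0\sup_{C',\mu'}P_{C'}^{\mu'}(\mathcal A)^{1/2}$$
for all $\mu$ supported in $Q$ with $\|\mu\|\le q$, and all events $\mathcal A$ supported in $Q$. The supremum is over regions $C'\supset Q$ and coefficients with $\|\mu'\|\le q$.

The weight $Y=1$ is tame, so theorem 3.3 is a special case of the next result.

**Theorem 6.4.** *Let $X,Y$ be bounded and blind on every disc contained in $Q$, with $Y$ $M_0$-tame. Let $Q'$ be a compact subset of the interior of $Q$, and let $q'<q$. Then $\mu\mapsto E_C^\mu[XY]$ is $C^\infty$ on $\{\mu\in L^\infty(Q'):\|\mu\|<q'\}$. Its $k$-th derivative is at most $M_kM_0\|X\|_\infty$, where $M_k$ depends only on $\kappa,k,Q,Q',q,q'$.*

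*Proof.* We may assume $M_0=\|X\|_\infty=1$. Put $V=XY$. We use twice the classical fact that a function of finitely many real variables whose pure partial derivatives of all orders are bounded is smooth, with interior bounds. This is elliptic regularity for $\sum_j\partial_j^{2m}$.

*Reduction.* Cut $Q'$ into finitely many pieces of small diameter. By the fact just recalled, it suffices to bound the derivatives of $s\mapsto E_C^{\mu+s\nu}[V]$, for $\nu$ supported in one piece and $\|\nu\|\le1$. Uniform bounds along all finite-dimensional affine subspaces then give Fréchet smoothness.

Uniformise $\mu$ and rescale. We may then assume that $V$ is blind on $\bar B(0,10)\subset Q$, and that the deformation is given by a holomorphic family $g_s$ of principal maps, conformal for $|z|>1$, with $g_0=\mathrm{id}$. Tameness persists, with a bound on the dilatations that depends only on $q$. All auxiliary coefficients below are small, so it applies to them.

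Suppose that $g-\mathrm{id}$ is small, bounded and holomorphic for $|z|>2$. Extend $g$ to a quasiconformal map $\tilde g$ that is conformal for $|z|>3$, and put $F(g)=E_{\tilde g(C)}[\tilde g\cdot V]$. By blindness, $F(g)$ does not depend on the extension. It is enough to prove that, for every $k$,
$$\Big|\sum_{j=0}^k(-1)^j\binom kjF(g_{jh})\Big|\le M_kh^k \tag{6.3}$$
for small $h>0$. Indeed the base point $\mu$ is arbitrary, so (6.3) bounds the $k$-th derivative.

*Step 1: mixed differences.* Let $g_0$ now denote any such map near the identity, and let $g_1,\dots,g_k$ be such maps with $|g_i-\mathrm{id}|\le h$. For $I\subset\{1,\dots,k\}$, let $g_I$ be the composition of the $g_i$, $i\in I$, written in increasing order. We claim that
$$\Big|\sum_I(-1)^{|I|}F(g_0\circ g_I)\Big|\le M_kh^{\alpha k}, \tag{6.4}$$
with $\alpha$ independent of $k$.

Take $\ell=\lfloor\frac13\log(1/h)\rfloor$. Place $k$ necklaces of order $\ell$ in separated annuli within $4<|z|<5$, numbered outwards. Let $\psi_i$ be the map (6.1) for $g_i$ and the $i$-th necklace, with coefficient $\mu_i$. The map $\tilde g_0\circ\psi_I$ equals $g_0\circ g_I$ for $|z|>6$. Its coefficient is $\mu_*+\sum_{i\in I}\mu_i$, where $\mu_*$ is that of $\tilde g_0$. By lemma 6.2(b), it suffices to prove (6.4) when each $\mu_i$ is restricted to finitely many beads.

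Let $E^I$ and $Z_I$ correspond to switching on the necklaces in $I$. For $I_0\subset\{1,\dots,k\}$ set
$$\Delta_V(I_0)=\sum_{I\subset I_0}(-1)^{|I_0\setminus I|}Z_IE^I[V].$$
Split according to the set $S\subset I_0$ of intact necklaces, and let $\mathbf 1_S$ be the corresponding indicator. By (6.2),
$$\Delta_V(I_0)=\sum_{S\subset I_0}\ \sum_{I\subset I_0\setminus S}\pm Z_IE^I\Big[V\mathbf 1_S\prod_{i\in S}(\mathcal J_i-1)\Big].$$
Each intact necklace contributes a factor $O(e^{-\ell/2})$. By tameness and lemma 6.2(a), the broken ones together contribute $O(e^{-\alpha\ell|I_0\setminus S|})$. The $Z_I$ are bounded, so
$$|\Delta_V(I_0)|\le M_ke^{-\alpha\ell|I_0|}.$$
The same bound holds for $V=1$.

Consider the polynomial $p_V(x)=\sum_{I_0}\Delta_V(I_0)\prod_{i\in I_0}x_i$. The ratio $p_V/p_1$ takes the value $E^I[V]$ at the vertex $I$ of the unit cube. Since $p_1(0)=1$, this ratio is holomorphic and bounded on a polydisc of radius $e^{\alpha\ell}/M_k$. Its mixed difference over the cube is an average of its mixed derivative, so Cauchy's estimate gives (6.4).

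*Step 2: flows.* Let $\varphi^v_s$ be the flow of a bounded holomorphic vector field $v$ on the exterior of a disc of radius less than $2$. Taking all $g_i=\varphi_h^v$ in (6.4), we find that $s\mapsto F(g_0\circ\varphi_s^v)$ has $k$-th differences $O(h^{\alpha k})$ for every $k$. Such a function is $C^\infty$, with bounds [DL, chapter 6].

Now consider
$$H(s_1,\dots,s_p)=F(\varphi^{v_1}_{s_1}\circ\cdots\circ\varphi^{v_p}_{s_p}).$$
Since $\varphi^v_s\circ g=g\circ\varphi_s^{g^*v}$, the dependence on each variable is of the form just treated. Hence $H$ is jointly smooth near $0$, with bounds.

*Step 3: general families.* Return to the family $g_s$. Matching Taylor coefficients in $s$ one at a time, choose $v_1,\dots,v_p$ such that
$$g_s=\varphi_s^{v_1}\circ\varphi_{s^2}^{v_2}\circ\cdots\circ\varphi_{s^p}^{v_p}\circ e_s,\qquad e_s=\mathrm{id}+O(s^{p+1}).$$
By (6.4) with $k=1$,
$$F(g_s)=H(s,s^2,\dots,s^p)+O(|s|^{\alpha(p+1)}).$$
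Choosing $\alpha(p+1)\ge k$ proves (6.3). ∎

## 7. Renormalised probabilities

The weights $Y[A,B]$ become singular as $B\uparrow A$. We show that they nevertheless remain tame.

### 7.1 Removing a hole

A *hull* is a compact set whose complement is a region containing $\infty$. For each large $\ell$, place $\ell$ necklaces of order $\ell$ in disjoint subannuli of $1+\frac1{\ell+1}<|z|<1+\frac1\ell$. Let $\mathcal B_\ell$ be the event that all of them are broken. Fix a large $\ell_0$, and by convention let $\mathcal B_{\ell_0-1}$ be the sure event.

**Lemma 7.1.** *For every $\eta>0$ there is $\epsilon_0>0$ with the following property. Let $H$ be a hull with $0\in H\subset B(0,\epsilon_0)$, and let $V\ge0$ be bounded and blind on $\bar B(0,2)$. Then*
$$E_{H^c}[V]\le M\sum_{\ell\ge\ell_0}e^{\eta\ell^2}\sup_\nu E^\nu[V\mathbf 1_{\mathcal B_{\ell-1}}],$$
*where $\nu$ is supported in $\frac14\le|z|\le\frac12$ and $\|\nu\|\le\frac12$.*

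*Proof.* Almost surely some $\mathcal B_\ell$ fails. Consider the first one that does. The function $V_\ell=V\mathbf 1_{\mathcal B_{\ell-1}}$ is blind on $\bar B(0,1+1/\ell)$. It suffices to bound $E_{H^c}[V_\ell\mathbf 1_{\mathcal G}]$, where $\mathcal G$ is the event that a given necklace of order $\ell$ is intact.

On the sphere, let $H'$ be the complement of the Markov domain of $\{|z|>\operatorname{cap}H\}\cup\{\infty\}$, based at $\infty$. By proposition 5.2, with probability at least $\frac12$ we have $H'\subset B(0,M\operatorname{cap}H)$. On this event let
$$h(z)=az+\sum_{m\ge0}b_mz^{-m}$$
map $H^c$ conformally onto $H'^c$. Then $1\le a\le M$, and the area theorem gives $|b_m|\le M\epsilon_0^{m+1}$.

To specify $h$ within $e^{-3\ell}|z|$ on $|z|\ge\frac14$, we need $O(1+\ell/\log(1/\epsilon_0))$ coefficients, each to accuracy $e^{-O(\ell)}$. For small $\epsilon_0$, these maps therefore fall into at most $Me^{\eta\ell^2/2}$ classes of that size. Choose a most probable class, and a member $h_0$ of it.

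For $h$ in this class, let $\psi$ be the map (6.1) for $g=h^{-1}\circ h_0$ and our necklace. By (6.2) and lemma 6.2(b),
$$E_{H^c}[V_\ell\mathbf 1_{\mathcal G}]\le M\,E_{H^c}^{\mu_\psi}[V_\ell].$$
The map $h\circ\psi$ is conformal from $(H^c,\mu_\psi)$ onto $H'^c$, and it equals $h_0$ outside the annulus of the necklace. Extend $h_0$ from $|z|\ge\frac12$ to a quasiconformal map $\tilde h_0$, linear on $|z|\le\frac14$, with small coefficient $\nu$. By blindness,
$$E_{H^c}^{\mu_\psi}[V_\ell]=E_{H'^c}[\tilde h_0\cdot V_\ell].$$

Now integrate over $H'$ in the class. By (C2),
$$P(\text{class})\,E_{H^c}[V_\ell\mathbf 1_{\mathcal G}]\le M\,E[\tilde h_0\cdot V_\ell]=M\,E^\nu[V_\ell].$$
The class has probability at least $e^{-\eta\ell^2/2}/M$. Summing over the $\ell$ necklaces, and then over $\ell$, gives the lemma. ∎

### 7.2 Tameness

Fix $C$, $X$ and $w_1,\dots,w_n$. Choose $d<1/400$ such that the discs $\bar B(w_j,\sqrt d)$ are disjoint and lie in $C\setminus\Sigma$. Put
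$$Q=\bigcup_j\{d\le|z-w_j|\le10d\},\qquad q=\tfrac12,\qquad Y_j=Y[A_j,B_j],$$
where $w_j\in B_j$.

It is convenient to work on the sphere. Let $\Omega_j$ be the Markov domain of $\hat{\mathbb C}\setminus\bar B_j$, based outside $A_j$. On $\mathcal E(A_j,B_j)$ it contains $A_j^c$. Suppose that $V$ is blind on a disc containing $\bar A_j$ and that $\mu$ vanishes there. Then (4.1) and (C2) give
$$E^\mu[Y_jV]=E\big[Y_j\,J_\mu(\Omega_j)\,E^\mu_{\Omega_j}[V]\big]. \tag{7.1}$$

We also need to move boundaries. Suppose that $\Omega^c$ and $\Omega'^c$ lie inside a disc on which $V$ is blind and $\mu$ vanishes. Suppose that a conformal map $\Omega'\to\Omega$ is close to the identity on a fixed annulus in this disc, surrounding both complements. Interpolating with the identity across the annulus, we obtain
$$E_\Omega^\mu[V]=E_{\Omega'}^{\mu+\nu}[V], \tag{7.2}$$
where $\nu$ is supported in the annulus and is correspondingly small.

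If $C=\hat{\mathbb C}$, put $Y_0=1$. Otherwise put $Y_0=Y[A_0,B_0]$, where $B_0$ and $A_0$ are Jordan domains exhausting $C$. The analogue of (7.1) holds with the Markov domain of $A_0$. With (7.2), theorem 3.3 and lemma 2.1, it gives
$$E^\mu[Y_0V]\to J_\mu(C)\,E^\mu_C[V] \tag{7.3}$$
for each observable $V$ supported in $C$. Estimates on the sphere that are uniform in $Y_0$ therefore pass to $C$.

**Proposition 7.2.** *There are $\epsilon_0$ and $M$ with the following property. Let $R_j\le d/2$ and $A_j\subset B(w_j,\epsilon_0R_j)$. Let $\mu$ be supported in $Q$ with $\|\mu\|\le\frac12$, and let the event $\mathcal A$ be supported in $\bigcup_j\{R_j<|z-w_j|\le10d\}$. Then*
$$E^\mu\Big[\mathbf 1_{\mathcal A}\prod_{j=0}^nY_j\Big]\le M\sup P_{C'}^{\mu'}(\mathcal A)^{1/2},$$
*the supremum being over $\|\mu'\|\le\frac12$ and regions $C'$ containing all the $\bar B(w_j,10d)$. The bound remains valid if some $Y_j$ are omitted. It also remains valid if one $Y_j$ is omitted and the sphere is replaced by $H^c$, for a hull $H$ with $w_j\in H\subset B(w_j,\epsilon_0R_j)$.*

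*Proof.* Remove the holes one at a time, starting with $H$ if it is present. For the $j$-th hole, use (7.1), in which $J_\mu(\Omega_j)$ is bounded by lemma 2.1. Uniformise the current coefficient, which vanishes on $B(w_j,d)$. Rescale so that the image of $B(w_j,R_j)$ contains $\bar B(0,2)$. By Koebe's theorem the hole is still of size $O(\epsilon_0)$, so lemma 7.1 applies. It introduces a coefficient $\nu^j$ and an event $\mathcal B^j_{\ell_j-1}$, both supported in $B(w_j,R_j)$.

Finally remove $Y_0$, by the analogue of (7.1). We obtain the bound
$$M\sum_{\ell_1,\dots,\ell_n}e^{\eta\sum_j\ell_j^2}\,\sup P_{C'}^{\mu'}\Big(\mathcal A\cap\bigcap_j\mathcal B^j_{\ell_j-1}\Big).$$
By Hölder's inequality and lemma 6.2(a) with $k=\ell_j-1$, the last probability is at most
$$M\,P_{C'}^{\mu'}(\mathcal A)^{1/2}\exp\Big(-\frac\alpha{2n}\sum_j\ell_j^2\Big).$$
Here $\alpha$ does not depend on $\epsilon_0$. The sum converges once $\eta<\alpha/2n$. ∎

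In particular, for small holes, all these products of weights are tame on $Q$, with a constant independent of the $A_j$ and $B_j$.

### 7.3 The limits

**Proposition 7.3.** *Let $\mu$ be supported in $\bigcup_j\{2d\le|z-w_j|\le3d\}$, with $\|\mu\|<\frac14$. For small enough holes, the limit*
$$F_A(\mu)=\lim_{B_j\uparrow A_j}E_C^\mu\Big[X\prod_{j=1}^nY_j\Big]$$
*exists. It is smooth in $\mu$, with bounds independent of the holes. As the holes shrink to the points $w_j$, we have $F_A(\mu)\to E_C^\mu[X]$.*

*Proof.* Fix $j$, and let $V$ be the product of $X$, $Y_0$ and any of the other weights. All estimates below are uniform in these weights. By (7.3), it then suffices to treat one hole at a time on the sphere.

*Existence.* As $B_j\uparrow A_j$, the domain $\Omega_j$ in (7.1) tends to $\Omega'=\hat{\mathbb C}\setminus\bar A_j$ in the Carathéodory sense, uniformly on $\mathcal E(A_j,B_j)$. Apply (7.2) in an annulus between the radii $d$ and $2d$. By proposition 7.2, theorem 6.4 applies in $\Omega'$. Hence
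$$E^\mu[Y_jV]\to J_\mu(\Omega')\,E^\mu_{\Omega'}[V].$$
By uniformity, the joint limit exists. Theorem 6.4 bounds the derivatives before the limit, and therefore after it.

*Shrinking.* By (7.1) and lemma 2.1, we must show that $E_{H^c}^\mu[V]-E^\mu[V]\to0$ as the hull $H\ni w_j$ shrinks.

We first reduce to bounded functions. Let $\mathcal G$ be the event that no loop crosses $\delta\le|z-w_j|\le\sqrt\delta$. By propositions 7.2 and 5.2, with $R_j=\delta/2$, its complement contributes $O(\delta^\alpha)$ to both terms when $H$ is small. Let $\Omega$ be the Markov domain of the exterior of $\bar B(w_j,\delta)$. On $\mathcal G$ we may replace $V$ by $E_\Omega^\mu[V]$. The function $V'=\mathbf 1_{\mathcal G}E^\mu_\Omega[V]$ is blind on $\bar B(w_j,\delta/2)$, and it is uniformly bounded by proposition 7.2.

It remains to treat such a $V'$. Uniformise $\mu$ and put $w_j=0$. We use a renewal argument, as in [KW]. By (C1), the logarithms of the capacities of the complements of the successive faces round $\infty$ form a random walk. Its steps have a density and a finite mean.

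Let $D$ be the first of these faces whose complement has capacity $x\ge\delta'$. By the renewal theorem, as $H$ shrinks, the law of $x$ converges in total variation to its law on the sphere. Moreover $x\le\sqrt{\delta'}$ with high probability, if $\delta'$ is small. Given $D$, the conditional expectation of $V'$ is then $E_D[V']$. By (7.2) and theorem 6.4, this equals $E_{\{|z|>x\}}[V']+O(x)$, a bounded function of $x$ up to a small error. Let $H$ shrink, then let $\delta'\to0$, and finally $\delta\to0$. ∎

## 8. The stress-energy tensor and the conformal Ward identities

### 8.1 A generating functional

Take $D_j=B(w_j,\sqrt d)$, and let $\mu_j$ be supported in $\bar B(w_j,4d)$, with $\|\mu_j\|<\frac12$. Write $Z_C(\mu_1,\dots,\mu_n)$ for the factor of section 4 with zero background, and set
$$\Phi_C(\mu_1,\dots,\mu_n;X)=Z_C(\mu_1,\dots,\mu_n)\,E_C^{\mu_1+\dots+\mu_n}[X].$$

Let $\mathcal G$ be the event that no loop crosses any of the annuli $5d\le|z-w_j|\le\sqrt d$. For $d$ small it has probability at least $\frac12$ under all these laws. By proposition 4.3,
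$$Z_C=E_C\Big[\mathbf 1_{\mathcal G}\prod_jJ_{\mu_j}(\Omega_j)\Big]\Big/P_C^{\mu_1+\dots+\mu_n}(\mathcal G),$$
where $\Omega_j$ is now the Markov domain of $D_j$. Lemma 2.1 and theorem 3.3 show that $Z_C$ and $\Phi_C$ are smooth.

**Lemma 8.1.** *There is a holomorphic function $\mathcal T_C(z_1,\dots,z_n;X)$ such that, for smooth $\nu_j$ and smooth families $\mu_j=t_j\nu_j+O(|t_j|^2)$,*
$$\partial_{t_1}\cdots\partial_{t_n}\Phi_C\big|_{t=0}=\Big(-\frac1\pi\Big)^n\int\mathcal T_C(z_1,\dots,z_n;X)\prod_j\nu_j(z_j)\,d^2z_j . \tag{8.1}$$

*Proof.* The left-hand side is a bounded complex multilinear form in the $\nu_j$, so it defines a distribution. Let $v$ be smooth and compactly supported in $B(w_j,4d)$. If $\mu_j$ is the coefficient of $\mathrm{id}+t_jv$, then neither factor of $\Phi_C$ depends on $t_j$. So the form vanishes when $\nu_j=\bar\partial v$, and Weyl's lemma applies. ∎

Since $Z_C$ does not depend on the choice of discs, neither does $\mathcal T_C$. Let $\chi_j$ be a smooth cut-off, equal to $0$ for $|z-w_j|\le2d$ and to $1$ for $|z-w_j|\ge3d$. For $h$ holomorphic near $\bar B(w_j,3d)$, Cauchy's formula gives
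$$-\frac1\pi\int\frac{\bar\partial\chi_j(z)}{w_j-z}\,h(z)\,d^2z=h(w_j). \tag{8.2}$$

### 8.2 Proof of theorem 3.4

The first assertion is proposition 7.3 with $\mu=0$.

Put $t_j=\epsilon_j^2e^{2i\theta_j}/16$ and $g_j(z)=z+t_j/(w_j-z)$. As observed in [DRC], $g_j$ maps the exterior of the round disc $O_j=B(w_j,b\epsilon_j/4)$ onto the exterior of $E_j$. Its inverse is conformal near $\partial E_j$. Extend the inverse to a quasiconformal map $h_j$, with coefficient $\hat\mu_j$ compactly supported in $E_j$.

Let $\mathcal E_j=\mathcal E(E_j,B_j)$, and let $\Omega_j$ be the Markov domain of $E_j$. Propositions 4.3 and 4.1 give
$$Z_C(\hat\mu_1,\dots,\hat\mu_n)\,E_C^{\sum\hat\mu_j}\Big[X\prod_j\mathbf 1_{\mathcal E_j}\Big]=E_C\Big[X\prod_jJ_{\hat\mu_j}(\Omega_j)\mathbf 1_{\mathcal E_j}\Big]$$
and
$$P^{\hat\mu_j}(\mathcal E_j)=E\big[J_{\hat\mu_j}(\Omega_j)\mathbf 1_{\mathcal E_j}\big].$$
On $\mathcal E_j$ we have $B_j\subset\Omega_j\subset E_j$, so $J_{\hat\mu_j}(\Omega_j)\to J_{\hat\mu_j}(E_j)$ uniformly. These factors cancel when we divide the first identity by the product of the second ones.

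Next, let $f_j=z+\chi_j\,(g_j^{-1}(z)-z)$, with coefficient $\mu_j(t_j)$. The map $f_j^{-1}\circ h_j$ is the identity outside $B(w_j,3d)$. It carries $\hat\mu_j$ to $\mu_j(t_j)$ and $E_j$ to $O_j$, and it changes neither $X$ nor $Z_C$. Also $P^{\hat\mu_j}(\mathcal E_j)=P(\mathcal E(O_j,h_jB_j))$. Letting $B_j\uparrow E_j$, we obtain the exact formula
$$P^{ren}(X;E_1,\dots,E_n)_C=Z_C\big(\mu_1(t_1),\dots,\mu_n(t_n)\big)\,F_O\Big(\sum_j\mu_j(t_j)\Big). \tag{8.3}$$

For fixed discs $O_j$, regard the right-hand side as a function $\Psi_O(t)$ on a fixed polydisc. By proposition 7.3, its derivatives are bounded uniformly in the radii, and it converges pointwise to $\Phi_C(\mu_1(t_1),\dots,\mu_n(t_n);X)$. It therefore converges with all its derivatives.

By Green's formula, the operation $\frac8{\pi\epsilon_j^2}\int d\theta_j\,e^{-2i\theta_j}$ is the average of $\partial_{t_j}$ over the disc $|t_j|\le\epsilon_j^2/16$. So the expression in definition 3.2 tends to $(-1)^n\partial_{t_1}\cdots\partial_{t_n}\Phi_C|_{t=0}$, however the $\epsilon_j$ tend to zero. Finally,
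$$\mu_j(t_j)=-t_j\frac{\bar\partial\chi_j}{w_j-z}+O(|t_j|^2).$$
By (8.1) and (8.2),
$$\langle T(w_1)\cdots T(w_n)X\rangle_C=\mathcal T_C(w_1,\dots,w_n;X).$$
This is holomorphic, symmetric and independent of $b$. ∎

### 8.3 Proofs of theorems 3.5 and 3.6

Let $g$ be conformal on $C$. The exponential in (4.3) is conformally invariant, so
$$\Phi_C(\mu_1,\dots,\mu_n;X)=\Phi_{g(C)}(g_*\mu_1,\dots,g_*\mu_n;g\cdot X)\prod_j\frac{J_{\mu_j}(D_j)}{J_{g_*\mu_j}(gD_j)} . \tag{8.4}$$
Take $\mu_j=t_j\nu_j$. By lemma 2.1(a) and the chain rule for the Schwarzian, the $j$-th ratio has $t_j$-derivative $-\frac1\pi\int\nu_j\,\frac c{12}\{g,\cdot\}$ at zero. Also,
$$\int(g_*\nu_j)\,h=\int\nu_j\,g'^2\,h\circ g$$
for any function $h$. Differentiating (8.4) once in each $t_j$ and using (8.1) gives theorem 3.5.

For theorem 3.6, add the point $w_0=w$. Let $\mu_0(t)$ be the coefficient of $f_t=z+\chi_0\,t/(w-z)$, which equals $g_t$ away from $w$. In (4.3), switch on $\mu_0$ first. This contributes $J_{\mu_0}(C)$, and the remaining exponentials can be computed in the coordinate $f_t$. Thus $\Phi_C(\mu_0,\mu_1,\dots,\mu_n;X)$ equals $J_{\mu_0}(C)$ times the right-hand side of (8.4), with $g=f_t$. Differentiating as before,
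$$\partial_{t_1}\cdots\partial_{t_n}\Phi_C\big|_{t_1=\dots=t_n=0}=J_{\mu_0(t)}(C)\,\Big\langle\prod_j(g_t\cdot T)(w_j)\;g_t\cdot X\Big\rangle_{g_t(C)},$$
where $\nu_j=\bar\partial\chi_j/(w_j-z)$.

Now apply $\partial_t$ at $t=0$. By (8.1) and (8.2), the left-hand side becomes $\langle T(w)\prod_jT(w_j)X\rangle_C$. By lemma 2.1(a) and (8.2), the derivative of $J_{\mu_0(t)}(C)$ is $\frac c{12}\{\phi_C,w\}$. This proves theorem 3.6. ∎

**Corollary 8.2.** *Let $X$ be an observable supported on points $x_1,\dots,x_m\in\mathbb H$, depending only on the numbers of loops that separate given subsets of them. Then $\mathcal T=\langle\prod_jT(w_j)X\rangle_{\mathbb H}$ is smooth in the $x_i$, and*
$$\begin{aligned}\Big\langle T(w)\prod_jT(w_j)X\Big\rangle_{\mathbb H}={}&\sum_i\Big(\frac{\partial_{x_i}}{w-x_i}+\frac{\partial_{\bar x_i}}{w-\bar x_i}\Big)\mathcal T+\sum_j\Big(\frac2{(w-w_j)^2}+\frac{\partial_{w_j}}{w-w_j}\Big)\mathcal T\\&+\sum_j\frac{c/2}{(w-w_j)^4}\Big\langle\prod_{l\ne j}T(w_l)X\Big\rangle_{\mathbb H}.\end{aligned}$$

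*Proof.* A small translation of $x_i$ is realised by a coefficient supported in an annulus round $x_i$. Smoothness therefore follows from theorem 3.3 and (8.1).

In theorem 3.6, use theorem 3.5 to map $g_t(\mathbb H)$ back to $\mathbb H$. The composite map is
$$z+\frac t{w-z}+\frac{\bar t}{\bar w-z}+O(|t|^2).$$
Its Schwarzian has $t$-derivative $6/(w-z)^4$. Expanding to first order gives the formula. ∎

The poles at $w=w_j$ are those of the Virasoro operator product expansion with central charge $c$.

## 9. Discussion

### 9.1 Renormalised probabilities and Loewner energy

Let $g$ be conformal near $\bar{\mathbb D}$, and put $A=g(\mathbb D)$. Extend $g$ quasiconformally, and apply (7.1) with $V=1$, lemma 2.1 and (2.3). This gives
$$\lim_{\varepsilon\to0}\frac{P\big(\mathcal E(A,g((1-\varepsilon)\mathbb D))\big)}{P\big(\mathcal E(\mathbb D,(1-\varepsilon)\mathbb D)\big)}=\exp\Big(\frac c{24}I^L(\partial A)\Big).$$
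So with the normalisation of [D1] for general shapes, the renormalised probability of $A$ on the sphere is this quantity, up to a constant. The same functional governs the SLE loop measure of small neighbourhoods of a curve [CW].

### 9.2 The other regularisation

In [D2], for $\kappa\le4$, the event $\mathcal E(A,B)$ is replaced by the event that some loop lies in $A\setminus\bar B$ and surrounds $B$. This event has positive probability by lemma 4.2. By (4.2), equation (7.1) holds for it, with $\Omega_j$ the exterior of the innermost such loop. Section 7 uses the weights $Y_j$ only through (7.1) and their supports. Hence both regularisations have the same limit, and theorems 3.4–3.6 apply to both.

### 9.3 Perspectives

Some questions remain open. We have constructed renormalised probabilities with several boundary components only for small holes, which is what the definition of $T$ requires. We have proved smoothness, whereas CFT suggests real analyticity. We have also not addressed the statement of universality in [D1], which concerns arbitrary local objects transforming like $T$. Finally, formula (8.3) suggests that the higher Fourier modes and other shapes considered in [D3] can be treated by the same method, leading to the Virasoro descendants of the identity.
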